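# Equidistribution of reductive orbits over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a semisimple group $G$ over a global function field $K$. A reductive subgroup without characters and an adelic point of $G$ together determine a probability measure on $G(K)\backslash G(\mathbb A)$. We describe the limits of these measures when the subgroup varies with bounded weights. Either all of the mass escapes or none does. In the second case the limit lives on an orbit of a fixed intermediate group $L$ and is invariant under the normal subgroup $L(\mathbb A)^+$. It is homogeneous if the characteristic is large, or if $L$ is a reductive $K$-group.

The main theorem has no condition on the characteristic, the constant field, the rank of the subgroups, or the splitting of any place. It proves the equidistribution conjecture discussed by Shende and Tsimerman, in its form as an invariance statement, for reductive subgroups over function fields. Two amendments are needed, and we show that both are unavoidable: the weights must be bounded, and $L$ may be algebraic only over a subfield $K^{p^j}$.

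The proof repeatedly replaces a torus orbit by an average of torus orbits of much smaller height. Its only analytic input is the Riemann hypothesis for curves.

## 1. Introduction

Let $K$ be a global function field of characteristic $p$, with constant field $\mathbb F_q$ and adeles $\mathbb A$. Let $G\subset \mathrm{SL}_n$ be a connected semisimple $K$-group, and put $X_G=G(K)\backslash G(\mathbb A)$. If $H\subset G$ is connected reductive and has no nontrivial $K$-characters, then $X_H\subset X_G$ carries an invariant probability measure $\mu_H$. We study its translates $\mu_Hg$, for $g\in G(\mathbb A)$.

Shende and Tsimerman [ST] begin from the expectation that such measures, together with zero, form a closed set. Characters of abelian quotients can confine a limit to part of an orbit, so we state this as an invariance property. For a cocharacter $\eta$ of a smooth connected group $L$, let $V_L(\eta)$ be the unipotent subgroup contracted by $\eta$. Let $L(\mathbb A)^+$ be the closed subgroup generated by the groups $V_L(\eta)(K_v)$, for all places $v$ and all $\eta$ defined over $K_v$.

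**Equidistribution conjecture.** *A nonzero limit of measures $\mu_{H_i}g_i$ is a probability measure. It is supported on $X_Lg$ and invariant under $g^{-1}L(\mathbb A)^+g$, for some algebraic subgroup $L$ and some $g\in G(\mathbb A)$.*

For semisimple $H_i$ the known results come from unipotent dynamics. Over number fields they rest on the theorems of Ratner and Mozes–Shah [Ra, MS, GO], and have been made effective [EMV, EMMV, ELMW]. Over function fields, Einsiedler and Ghosh [EG] classify the measures invariant under semisimple groups in large characteristic, and Mohammadi and Tamam [MT] treat certain adelic orbits quantitatively.

For tori the methods have been tied to particular groups. The case $G=\mathrm{PGL}_2$ goes back to Linnik and Duke [Lin, Du]; see [Sae] for function fields. Measure rigidity handles cubic fields [ELMV], and recently totally real fields of prime degree [OA]. A rank one torus in $\mathrm{PGL}_2\times\mathrm{PGL}_2$ is the subject of the mixing conjecture of Michel and Venkatesh. Over $\mathbb Q$ this was proved conditionally in [Kh, BBK], and then by Kim [Ki]. Over $\mathbb F_q(t)$, Shende and Tsimerman reduced it to a bound on Betti numbers. Sawin [Saw] proved that bound and obtained the conjecture for $q>28^4$.

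We treat all $G$ and all reductive $H_i$ together. Say that the $H_i$ have *bounded weights* if their maximal tori fall into finitely many conjugacy classes in $\mathrm{SL}_n$ over $\overline K$. If the supports of the measures $\mu_i=\mu_{H_i}g_i$ leave every compact set, then $\mu_i\to0$. Our main theorem covers the remaining case.

**Theorem 1.1.** *Let the $H_i$ have bounded weights. There is a power $J$ of $p$, depending only on the weights, for which the following holds with $k=K^J$.*

*Suppose the supports of the $\mu_i$ all meet one compact set. Then the $\mu_i$ are tight. After passing to a subsequence, there are a smooth connected $k$-subgroup $L\subset\operatorname{Res}_{K/k}G$ without nontrivial $k$-characters, and elements $\gamma_i\in G(K)$, $x_i\in H_i(\mathbb A)$, such that:*

1. *$\gamma_i(\operatorname{Res}_{K/k}H_i)\gamma_i^{-1}\subset L$, and $\gamma_ix_ig_i$ converges to some $g\in G(\mathbb A)$;*
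2. *$\mu_i$ converges to a probability measure on $X_Lg$ which is invariant under $g^{-1}L(\mathbb A)^+g$.*

For a $k$-group $L$, the groups $L(\mathbb A)$ and $L(\mathbb A)^+$ are formed with the adeles of $k$. They are subgroups of $G(\mathbb A)$, and $X_L=L(k)\backslash L(\mathbb A)$.

**Corollary 1.2.** *Let $G$ be simply connected and let the $H_i$ have bounded weights. Then $\mu_i\to\mu_G$ unless, along a subsequence, the supports leave every compact set or lie in $X_Lg_i'$, where $L$ is a fixed proper subgroup as above and $g_i'$ is bounded.*

The theorem is false for unbounded weights. It is also false with $k=K$, already for tori in $\mathrm{SL}_2$ when $p=2$. Both examples are in Section 4.4. Usually, however, the subfield can be removed and the limit identified. Call a probability measure *homogeneous* if it is the invariant measure on a closed orbit of a closed subgroup of $G(\mathbb A)$.

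**Theorem 1.3.** *In Theorem 1.1:*

1. *If no nonzero weight of a maximal torus of $H_i$ on $\operatorname{Lie}G$ is divisible by $p$, one may take $k=K$.*
2. *If $k=K$ and $L$ is reductive, the limit is homogeneous.*
3. *If $p$ is large in terms of $n$ and the weights, one may take $k=K$, and the limit is always homogeneous.*

In particular, Duke's theorem extends to groups of every type, with no restriction on conductors.

**Corollary 1.4.** *Suppose $G$ is adjoint or $p$ is odd. Let each $H_i$ contain a maximal torus of $G$, and let the $g_i$ be arbitrary. Then the $\mu_i$ are tight and all their limits are homogeneous. If no proper $K$-subgroup contains $G(K)$-conjugates of infinitely many $H_i$, every limit is $G(\mathbb A)^+$-invariant.*

We do not treat nonreductive $H_i$. Outside the cases of Theorem 1.3 we prove invariance but do not claim homogeneity.

Here is the method. Consider a torus orbit of logarithmic height $h$. By the Riemann hypothesis, its measure is recovered from a typical point by averaging over $2^m$ translations, built from $O(m)$ places, where $m$ is a power of $\log h$. Two typical points which are congruent at those places differ by an element that almost preserves the measure. Such pairs produce rational elements, and these generate, together with the torus, a group $L$ of height $(\log h)^{O(1)}$. We deduce that the measure is close to an average of torus orbits in $L$, again of height $(\log h)^{O(1)}$, and we repeat until the height is bounded. The subfield $k$ is chosen so that every local question is decided over a residue field. This avoids Lie algebras and separability assumptions.

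Several ideas come from earlier work. Obtaining invariance from generic points whose displacement commutes with the averaging is part of Ratner's method. The combination of almost invariance with a closing lemma follows [EMV, EMMV]. Lindenstrauss [Li] discovered the rigidity of adelic torus actions, and Kim [Ki] averages over $2^m$ translations at split primes.

Section 2 collects the algebra and constructs generic tori of small height. Section 3 contains the main argument, which lowers the height of a torus orbit. Section 4 deduces the results above and gives the examples. Appendix A justifies our estimates for the heights of algebraic constructions.

## 2. Geometry of subgroups generated by tori

### 2.1. Restriction of scalars

We may assume that the maximal tori of all the $H_i$ are geometrically conjugate to the image of one diagonal embedding $\lambda_0:\mathbb G_m^r\to\mathrm{SL}_n$, with $r\ge1$. Choose a power $J$ of $p$ such that the weights of each coordinate cocharacter of $\lambda_0$ lie in an interval of length $J$.

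Put $k=K^J$ and write $K=k(\tau)$, with $\tau$ a separating element. The two fields have the same places and residue fields. We identify their separable extensions. Put $\mathbf S=\operatorname{Res}_{K/k}\mathrm{SL}_n$, and define $\mathbf G$ and $\mathbf H$ likewise. Thus $\mathbf S(k_v)=\mathrm{SL}_n(K_v)$. If $\varpi_v$ is a uniformizer of $K_v$, reduction to the residue field $\mathbb F_v$ of $k_v$ means reduction of matrices modulo $\varpi_v^J$.

A *parameter* is a homomorphism $\lambda:\mathbb G_m^r\to\mathrm{SL}_n$ over $K^s$ which is conjugate to $\lambda_0$. Let $T_\lambda\subset\mathbf S_{k^s}$ be the image of its Weil restriction. This group is commutative and has the same centralizer as its maximal torus. We say that $\lambda$ *lies in* a torus $D\subset\mathbf S$ if that maximal torus does. At most
$$d:=n!$$
parameters lie in a given torus. So a parameter lying in a $k$-torus has commuting Galois conjugates, and its field of definition has degree at most $d$.

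A $k$-subgroup $L$ is *generated by the class of $\lambda$* if it is generated by the $L(k^s)$-conjugates of the Galois conjugates of $T_\lambda$. An example is $\mathbf H$, where we may take $T_\lambda$ to be a Cartan subgroup.

We use three facts about a smooth connected affine group $L$ over any field.

- Its maximal tori are conjugate over the separable closure [CGP, A.2.10].
- Its variety of maximal tori $\mathcal D_L$ is smooth and rational [SGA3, XIV 6.1; BS].
- For a cocharacter $\eta$, multiplication $V_L(-\eta)\times Z_L(\eta)\times V_L(\eta)\to L$ is an open immersion, and the three factors are smooth and connected [CGP, 2.1.8].

**Lemma 2.1.** *There is a $k$-representation $W$ of $\mathbf S$ with the following property. If a $k$-subgroup $L$ is generated over $k^s$ by groups $T_\lambda$, or if $L=\mathbf G$, then $L(\bar k)$ and its normalizer are stabilizers of $k$-rational lines in $W$.*

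*Proof.* A group of the first kind is the closure of a product of at most $\dim\mathbf S$ groups $T_\lambda$. So $L$ has bounded degree, and is cut out as a set by the polynomials of some bounded degree that vanish on it. Take the Plücker line of this space of polynomials, once for the action by translation and once for the action by conjugation. ∎

We add $\bigwedge_k K^n$ to $W$ as a summand. From now on a *line* is a $k$-rational line in $W$. The *connected stabilizer* of a set of lines is the identity component of the Zariski closure of the group of $k^s$-points preserving each of them. It is a smooth $k$-group, and its formation commutes with separable extension [CGP, C.4.1].

Write $X=X_{\mathrm{SL}_n}$. A smooth connected $k$-subgroup $L$ without characters is the stabilizer of a vector in some representation. Hence $X_L\to X$ is a closed embedding.

### 2.2. Heights

All heights are logarithmic, to base $q$. For $g\in\mathrm{SL}_n(\mathbb A)$ put $|g|=\sum_v\log\|g_v\|_v$, using the maximum norm. The *depth* of a point of $X$ is the least $|g|$ among its representatives.

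Let $\mathcal K=\prod_v\mathcal K_v$, with $\mathcal K_v=\mathrm{SL}_n(\mathcal O_v)$. For an effective divisor $N$, let $\mathcal K(N)$ be the principal congruence subgroup, and let $\|\cdot\|_N$ be the total variation norm on the discrete set $X/\mathcal K(N)$.

A point of $X$ gives a vector bundle of degree zero. By reduction theory [Ha], one plus its depth is comparable to one plus its largest Harder–Narasimhan slope. Moreover, the points of depth at most $R$ have at most
$$(R+2)^{O(1)}q^{n^2\deg N}\tag{2.1}$$
images in $X/\mathcal K(N)$.

Choose $\mathcal K_v$-invariant norms on $W\otimes k_v$, given by a fixed basis for almost all $v$. On $\bigwedge_kK^n$ use the lattices $\mathcal O_v^n$. The height of the line $\Lambda=kw$ *at* $y\in \mathrm{SL}_n(\mathbb A)$ is
$$\operatorname{ht}_y(\Lambda)=\sum_v\log\|y_v^{-1}w\|_v .$$
It differs from the ordinary height $\operatorname{ht}_1(\Lambda)$ by $O(|y|)$, and $\operatorname{ht}_{\gamma y}(\gamma\Lambda)=\operatorname{ht}_y(\Lambda)$ for rational $\gamma$. A subspace of $K^n$ determines a subbundle at $y$. The height of its Plücker line is minus the degree of this subbundle, up to a constant depending on the dimension.

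Heights of fields, parameters and subgroups are defined in Appendix A. We use Lemma A.1 throughout. It says that standard algebraic constructions, applied to data of height $O(R)$, give objects of height $O(R)$ with good reduction outside $O(R)$ places.

**Lemma 2.2.** *Let $L$ be the stabilizer of a line $\Lambda$ of height $O(R)$, where $R\geq1$. Let $z,z'$ lie in the same coset $L(\mathbb A)y$, with $|z|\ll R$ and $\operatorname{ht}_{z'}(\Lambda)\le O(R)$. Suppose $\gamma\in\mathrm{SL}_n(K)$ and $\gamma z'\in z\mathcal K(N)$, where $\deg N$ exceeds a large multiple of $R$. Then $\gamma\in L(k)$. If $z=z'$, then $\gamma=1$.*

*Proof.* Write $\gamma z'=zu$ and $\Lambda=kw$. Both $\Lambda$ and $\gamma\Lambda$ have height at most $O(R)$ at $z$, and $z^{-1}\gamma\Lambda=uz^{-1}\Lambda$ at each place. Hence
$$\sum_v\log\|z_v^{-1}(w\wedge\gamma w)\|_v\le O(R)-J^{-1}\deg N .$$
The product formula forces $w\wedge\gamma w=0$. For the last assertion, apply the product formula to the entries of $\gamma-1=z(u-1)z^{-1}$. ∎

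### 2.3. Generic tori

Let $h$ be large and put $\ell=\log h$. All the field extensions below are separable of bounded degree. Fix an integer $e$ divisible by all these degrees, and let $\delta$ be the least multiple of $e$ exceeding $20\ell$. By Weil's theorem, such an extension of height $O(h)$ has at least $h^{15}$ places of degree $\delta$ lying over places of $K$ of degree $\delta$.

**Proposition 2.3.** *Let $\ell^4\le M\le\ell^{O(1)}$. Let $L$ have height $O(M)$ and be generated by the class of $\lambda$. Suppose $\lambda$ is defined over a field $E$ of degree at most $d^2$ and height $O(h)$. Let $E_0\subset E$ be the field of definition of its $L(k^s)$-conjugacy class.*

*Then $\lambda$ has an $L(k^s)$-conjugate $\lambda'$ of height $O(M^6)$, lying in a $k$-torus, such that:*

1. *every $T_{\lambda'}$-invariant line of height at most $M^4$ is $L$-invariant;*
2. *the field of definition $E'$ of $\lambda'$ is linearly disjoint over $E_0$ from the Galois closure of $EF_1/K$, for every $F_1/K$ of degree at most $d^2$ and height at most $M$.*

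*Proof.* Choose a maximal torus $D_0\subset L$ and a birational map from affine space to $\mathcal D_L$, both of height $O(M)$. Pick coordinates at random from the Riemann–Roch space of a divisor of degree $M^6+O(1)$ supported at a fixed place. With probability $1-O(q^{-M^6})$ they define a torus $D$. Let $\lambda'$ be a conjugate of $\lambda$ lying in $D$.

The pairs $(D,\lambda')$ form a finite cover of $\mathcal D_L$. It is geometrically irreducible, since $L$ acts transitively on it. If a line is not $L$-invariant, the pairs for which $T_{\lambda'}$ preserves it therefore lie over a proper subvariety of bounded degree. Our point belongs to that subvariety with probability $O(q^{-M^6})$. There are $q^{O(M^4)}$ lines to consider, so (1) holds with probability $1-o(1)$.

Fix $F_1$. Let $F_2$ be the Galois closure of the compositum of $E$, $F_1$ and the splitting field of $D_0$. Over $F_2$, the map $L/Z_L(D_0)\to\mathcal D_L$ is a geometrically connected Galois cover, whose group is the Weyl group. Choose $M^5$ places of degree $\delta$ which split in $F_2$ and at which this cover has good reduction.

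The reductions of our point at these places are independent and uniform. By Lang–Weil, each conjugacy class of the Weyl group is the Frobenius class at a given place with probability $\gg1$. So all classes occur, except with probability $\exp(-c_1M^5)$ for some $c_1>0$.

A proper subgroup of a finite group misses some conjugacy class. When all classes occur, the absolute Galois group of $F_2$ therefore acts transitively on the conjugates of $\lambda$ lying in $D$. The absolute Galois group of $E_0$ preserves this set, so $[E'F_2:F_2]=[E':E_0]$. There are only $q^{O(M)}$ fields $F_1$, so (2) also holds with probability $1-o(1)$. ∎

## 3. Dynamics of torus orbits

Fix an effective divisor $N$ and a constant $c\ge0$. Implied constants may depend on these and on $K,G,n,\lambda_0$. The number $h$ is sufficiently large in terms of the same data.

### 3.1. Toral measures

A *datum* is a triple $(E,\lambda,y)$. Here $E\subset K^s$ is finite over $K$, $\lambda$ is a parameter over $E$ with commuting Galois conjugates, and $y\in\mathrm{SL}_n(\mathbb A)$. The product of the conjugates of $\lambda$ over the embeddings of $E$ defines a homomorphism
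$$\varphi:\operatorname{Res}_{E/k}\mathbb G_m^r\to\mathbf S .$$
Write $T$ for its image. A line or subspace is called *invariant* if $T$ preserves it. Being rational, it is invariant as soon as $T_\lambda$ preserves it.

Let $\mathbb A_E^1$ denote the ideles of degree zero, and put $\mathcal C=(\mathbb A_E^1/E^\times)^r$. The *toral measure* $\nu$ of the datum is the image of the Haar probability measure of $\mathcal C$ under $t\mapsto[\varphi(t)y]$. It is right invariant under the elements
$$a(t):=y^{-1}\varphi(t)y .$$
Since $\mathcal C$ is compact, an invariant line has the same height at every $\varphi(t)y$.

For $\gamma\in\mathrm{SL}_n(K)$ and $t\in(\mathbb A^1_E)^r$, we regard $(E,\gamma\lambda\gamma^{-1},\gamma\varphi(t)y)$ as another *representative* of the datum. It gives the same $\nu$ and the same $a$.

**Definition.** A datum is *$h$-admissible* if:

- (A1) in some representative, $E$, $\lambda$ and $y$ have height at most $h$;
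- (A2) $[E:K]\le d^2$, and each subextension of height at most $h^{1/10}$ has degree at most $d$;
- (A3) every invariant subspace of $K^n$ has degree at most $c$ at $y$.

Fix an $h$-admissible datum. By Riemann–Roch, each class in $\mathcal C$ contains some $t$ which is a unit outside $O(h)$ places and has $|\varphi(t)|\ll h$. So the support of $\nu$ has depth $O(h)$. It also follows that any representative with $|y|\le h$ is obtained from the one in (A1) using a $\gamma$ of height $O(h)$. Its parameter therefore has height $O(h)$. We use only such representatives.

Suppose more generally that $\lambda$ and $y$ have height at most $R$. Clearing the denominators of $y$ and of the projectors onto the weight spaces gives a divisor $\mathfrak m$ of $K$, of degree $O(R+\deg N')$, such that
$$a(t)\in\mathcal K(N')\quad\text{for all unit ideles }t\equiv1 \pmod{\mathfrak m}.\tag{3.1}$$
The same $\mathfrak m$ works if $E$ is enlarged.

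For almost every $v$, the element $\varpi_v=\tau-c_v$ is a uniformizer, where $c_v\in\mathbb F_v\subset k_v$ is the value of $\tau$. Call $v$ *bad* if this fails, if $E$ ramifies, or if $y$ or the projectors of $\lambda$ are not integral. There are $O(h)$ bad places. We will enlarge this set several times, keeping its size $O(h)$.

A *step* is an element $b\in(\mathbb A_E^1)^r$ each of whose coordinates is $\varpi_v$ at one place, $\varpi_{v'}^{-1}$ at another, and $1$ elsewhere. We require the $2r$ places of $E$ involved to have degree $\delta$ and to lie over distinct good places of $K$ of degree $\delta$. At each of these places $\varphi(b)_v=\eta(\varpi_v)^{\pm1}$, where $\eta$ is a coordinate of $\lambda$, defined over $\mathcal O_v$. In particular $|a(b)|\ll\delta$.

**Lemma 3.1.** *Let $\chi$ be a nontrivial character of $\mathcal C$ whose conductor has degree $O(h)$. A uniformly random step satisfies $|\mathbb E\chi(b)|\le1/2$. The same holds for any field of bounded degree and height $O(h)$ in place of $E$.*

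*Proof.* Some coordinate of $\chi$ is nontrivial on ideles of degree zero. By Weil's theorem its sum over the places of degree $\delta$ is $O(hq^{\delta/2})$. There are $\gg q^\delta/\delta$ such places, and we exclude only $O(h+q^{\delta/2})$ of them. Finally $q^\delta\ge h^{20}$. ∎

### 3.2. Recurrence

**Lemma 3.2.** *Let $\Lambda$ be a line of height $O(h)$ which is not invariant. There are $O(h)$ places with the following property. If $b$ is a nonempty product of steps whose places are distinct and avoid these, and $t$ is a unit at the places of $b$, then*
$$\operatorname{ht}_{\varphi(tb)y}(\Lambda)>\operatorname{ht}_{\varphi(t)y}(\Lambda).$$

*Proof.* Let $\Lambda=kw$, and let $\eta$ be a coordinate of $\lambda$. For a variable $x$, the element $\tau-x$ is a point of $\operatorname{Res}_{K/k}\mathbb G_m$ away from the zero of $f(x)=\tau^J-x^J$. This polynomial is irreducible over $k^s$. So we can write
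$$\eta(\tau-x)^{\pm1}w=f(x)^{-o_\pm}P_\pm(x),$$
where $o_\pm\in\mathbb Z$ and the $P_\pm$ are vector polynomials of height $O(h)$ with $P_\pm(\tau)\ne0$.

Now $f(c_v)$ is a uniformizer of $k_v$. Outside $O(h)$ places, $w$ and $P_\pm(c_v)\equiv P_\pm(\tau)$ have norm one. Each step therefore changes the height by $\delta\sum_\eta(o_++o_-)$.

Suppose $w$ has a nonzero component of weight $\alpha$ for $\eta(\mathbb G_m)$. Letting $x\to\infty$ shows that the corresponding component of $P_\pm$ has degree $Jo_\pm\pm\alpha$. Both degrees are nonnegative, so $o_++o_-\ge0$.

If equality holds, all these degrees are zero. Then $P_+$ is constant, and every $\eta(\tau-x)$ preserves $\Lambda$. Only one weight $\alpha$ occurs, so $\eta(\mathbb G_m)$ preserves $\Lambda$ too. Over $\bar k$ a polynomial in $\tau$ factors into linear terms, so these elements generate the image of $\operatorname{Res}\eta$. As $\Lambda$ is not invariant, equality fails for some $\eta$. ∎

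**Lemma 3.3.** *Let $s\le h$, and partition $\mathcal C$ into $Q$ measurable parts. Outside a set of measure $O(h^2Q2^{-s})$, each $t$ has the following property.*

*For every line $\Lambda$ which is not invariant and has height at most $h$ at $\varphi(t)y$, there is a product $b$ of at most $s$ steps such that $tb$ lies in the same part as $t$, and $\Lambda$ has strictly larger height at $\varphi(tb)y$.*

*Proof.* Choose $\lceil h^2\rceil$ families of $s$ steps, with all places distinct. Fix a family $b_1,\dots,b_s$ and a part $Z$. Consider the $t\in Z$ such that $t\prod b_i^{\epsilon_i}\notin Z$ for every nonzero $\epsilon\in\{0,\pm1\}^s$. The translates of this set indexed by $\epsilon\in\{0,1\}^s$ are disjoint, so it has measure at most $2^{-s}$. Discard all these sets.

For a remaining class, choose $t$ with $|\varphi(t)|\ll h$ which is a unit outside $O(h)$ places. Given $\Lambda$, some family avoids these places and those of Lemma 3.2. That family supplies $b$. ∎

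**Corollary 3.4.** *The points of depth greater than $\ell^3$ have $\nu$-measure at most $1/h$.*

*Proof.* Partition $\mathcal C$ by Harder–Narasimhan polygon. There are $h^{O(1)}$ parts. Take $s=\lfloor\ell^{3/2}\rfloor$ and let $t$ be as in Lemma 3.3.

Suppose two consecutive slopes at $\varphi(t)y$ differ by more than a large multiple of $s\delta$, and let $Y$ be the corresponding term of the filtration. Its degree exceeds that of every other subspace of the same dimension by at least this difference. Translating by $s$ steps changes degrees by $O(s\delta)$. So $Y$ still has maximal degree after such a translation, and its degree is unchanged if the polygon is unchanged.

By Lemma 3.3, $Y$ is invariant. Its degree exceeds $c$, contrary to (A3). Thus all slopes are $O(s\delta)=O(\ell^{5/2})$. ∎

### 3.3. The intermediate group

Let $L_R$ be the connected stabilizer of the invariant lines of height at most $R$ at $y$. These groups contain $T$ and decrease with $R$. So there is a least $j\le\dim\mathbf S$ such that $M=\ell^{4\cdot100^j}$ satisfies $L_M=L_{M^{100}}$. We call $M$ the *scale* of the datum and put $L=L_M$. By construction,
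$$\text{every invariant line of height at most $M^{100}$ at $y$ is $L$-invariant.}\tag{3.2}$$
The scale does not depend on the representative, and $L$ changes by conjugation. From now on we use representatives with $|y|\le M$. They exist by Corollary 3.4.

**Lemma 3.5.** *The group $L$ is generated by the class of $\lambda$. Both $L$ and its line in $W$ have height $O(M)$.*

*Proof.* Preserving a line is a linear condition on an endomorphism of $W$. So boundedly many lines of height $O(M)$ define $L$, and $L$ has height $O(M)$. It has a maximal torus of height $O(M)$, in which some conjugate of $\lambda$ lies.

The normal closure $L'$ of $T$ in $L$ can be constructed from this conjugate, so it too has height $O(M)$. The line attached to $L'$ by Lemma 2.1 is invariant and has height $O(M)$. By (3.2) it is $L$-invariant, so $L=L'$. ∎

Put
$$U=y^{-1}L(\mathbb A)y\cap\mathcal K(N),\qquad U^a=U\cap aUa^{-1}.$$
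These groups do not depend on the representative.

### 3.4. Almost invariance

**Proposition 3.6.** *After enlarging the bad set, there are subgroups $\Sigma_v\subset U_v$, for the good places $v$ of degree $\delta$, with the following properties.*

1. *If $N'$ has degree at most $M^{30}$ and contains no bad place of degree $\delta$, then $\|\nu\sigma-\nu\|_{N'}\le\exp(-M^{50})$ for all $\sigma\in\prod_v\Sigma_v$.*
2. *For every step $b$, we have $U_v=U_v^{a(b)}\,\Sigma_v$.*

*Proof.* The statement does not depend on the representative, so we may change it during the proof.

*Generic points.* Choose $m=\lceil M^{60}\rceil$ independent random steps $b_1,\dots,b_m$. For $t\in\mathcal C$, let $\nu_t$ be the average of the point masses at $[\varphi(t\prod b_i^{\epsilon_i})y]$, over $\epsilon\in\{0,1\}^m$. A character as in Lemma 3.1 satisfies
$$\mathbb E\Big|\prod_i\frac{1+\chi(b_i)}2\Big|^2\le(3/4)^m .$$
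Apply Parseval to the indicator function of each point of $X/\mathcal K(N')$. By (3.1) and (2.1),
$$\mathbb E\int_{\mathcal C}\ \sum_{\deg N'\le M^{30}}\|\nu_t-\nu\|_{N'}\,dt\le q^{O(M^{30})}(3/4)^{m/2}.$$
We can therefore fix steps, with distinct places, such that the sum is at most $\exp(-M^{55})$ for all $t$ outside a set of measure $o(1)$. Call these $t$ *generic*. Let $P$ be $J$ times the sum of the places of $K$ used, and declare those places bad.

Suppose generic elements give points $x$ and $xu$, with $u\in\mathcal K(P)$. Let $a=a(\prod b_i^{\epsilon_i})$. By the choice of $J$, the element $a^{-1}ua$ is integral at the places of $P$. It equals $u$ elsewhere. So $xua$ and $xau$ agree in $X/\mathcal K(N')$ whenever $N'$ is prime to $P$. Averaging over $\epsilon$ gives
$$\|\nu u-\nu\|_{N'}\le2\exp(-M^{55})\tag{3.3}$$
for all $N'$ as in (1).

*Returns.* Partition $\mathcal C$ according to the image in $X/\mathcal K(P)$ and according to genericity. There are $q^{O(m\delta)}$ parts. Apply Lemma 3.3 with $s=\lceil M^{61}\rceil$. Some generic point of depth at most $\ell^3$ satisfies its conclusion. Choose the representative so that this point is $t=1$ and $|y|\le M$.

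Call $\gamma\in\mathrm{SL}_n(K)$ a *return* if
$$\gamma\varphi(b)y=yu$$
for some $u\in\mathcal K(P)$ and some generic $b$ which is a product of at most $s$ steps. Then $u$ satisfies (3.3) and $|\gamma|\ll M^{62}$. By Lemma 2.2, $\gamma\in L(k)$.

We claim that a line $\Lambda$ preserved by all returns is $L$-invariant. Such a line has the same height at $\varphi(b)y$ as at $y$, for each $b$ occurring in a return. If this height is at most $M^{100}$, the line is invariant by Lemma 3.3, and so is $L$-invariant by (3.2).

In general, $\Lambda$ lies in a common eigenspace of the returns. The eigenvalues have height $O(M^{62})$, and boundedly many of the equations define the eigenspace. So it has a basis of height $O(M^{62})$. The case just proved applies to the basis vectors and to their sum. Hence $L$ acts on the eigenspace by scalars, which proves the claim.

Let $L_1$ be generated by the conjugates of $T$ under the group generated by the returns. Apply the claim to the line attached to the normalizer of $L_1$. It shows that $L_1$ is normal in $L$, so $L_1=L$ by Lemma 3.5. The conjugates by words of length at most $i$ generate an increasing sequence of connected groups, which stabilizes by $i=\dim L$. Thus there are boundedly many words $\gamma_j$ in the returns, of bounded length, for which
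$$(t_j)_j\longmapsto\prod_j\gamma_j\varphi(t_j)\gamma_j^{-1}\tag{3.4}$$
is a dominant map to $L$.

*The groups $\Sigma_v$.* Declare bad the places where $L$ or the map (3.4) has bad reduction, and the places of the steps occurring in the words $\gamma_j$. For a good $v$, let $\Sigma_v$ be generated by the elements
$$y_v^{-1}\gamma_j\varphi(t)\gamma_j^{-1}y_v,$$
where $t$ runs over the units of $(E\otimes K_v)^r$.

Each return occurring in the $\gamma_j$ has $u_v=y_v^{-1}\gamma y_v$. So these generators have the form $u_ja(t)u_j^{-1}$, where $u_j$ is a word in elements satisfying (3.3). The elements $a(t)$ preserve $\nu$ exactly. In the finite group $\mathcal K/\mathcal K(N')$, every word can be shortened to length $q^{O(M^{30})}$. This group acts isometrically for $\|\cdot\|_{N'}$, so (1) follows from (3.3).

For (2), conjugate by $y_v$ and let $\bar\Sigma$ be the image of $\Sigma_v$ in $L(\mathbb F_v)$. The reduction of (3.4) is dominant, so Lang–Weil shows that $\bar\Sigma$ has bounded index. Its normal core $\bar\Sigma_0$ also has bounded index.

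Let $\eta$ be the cocharacter used by $b$ at $v$. Since $\mathbb F_v$ is large, $\bar\Sigma_0$ contains $\zeta=\eta(x)$ for some $x\in\mathbb F_v^\times$ of order greater than $J$. The centralizer of $\zeta$ in $V_L(\pm\eta)(\mathbb F_v)$ is trivial. So $w\mapsto w\zeta w^{-1}\zeta^{-1}$ permutes each of these two finite groups, and both lie in $\bar\Sigma_0$.

The subgroup $Z_L(\eta)(\mathbb F_v)\bar\Sigma_0$ now contains the open cell. By Lang–Weil it contains more than half of $L(\mathbb F_v)$, so it is the whole group. Finally, an integral matrix which commutes with $\eta$ modulo $\varpi_v^J$ remains integral after conjugation by $\eta(\varpi_v)^{\pm1}$. This proves (2). ∎

### 3.5. The density of the measure

View $\nu$ as a measure on $L(k)\backslash L(\mathbb A)y$, and let $\tilde\nu$ be its $L(k)$-invariant lift to $L(\mathbb A)y$. Put
$$\rho(z)=\tilde\nu(zU).$$
This function is left $L(k)$-invariant and right $U$-invariant.

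**Proposition 3.7.** *Let $z\in L(\mathbb A)y$ with $|z|\ll M^{20}$. Let $b$ be a product of $O(M^3)$ steps with distinct places, and put $a=a(b)$. Then*
$$\tilde\nu(zU^a)=\frac{\rho(z)}{[U:U^a]}+O(\exp(-M^{45})),\tag{3.5}$$
$$\rho(zg)=\rho(z)+O(\exp(-M^{40}))\qquad\text{for } g\in UaU.\tag{3.6}$$

*Proof.* Let $N'$ be the sum of $N$, of $J$ times the places of $b$, and of a multiple of a fixed place having degree about $M^{21}$. The set $zU^a$ is a disjoint union of $q^{O(M^{21})}$ sets $z_1\mathcal K(N')\cap L(\mathbb A)y$, with $z_1\in zU^a$. By Lemma 2.2, the $\tilde\nu$-mass of such a set is the $\nu$-mass of the corresponding point of $X/\mathcal K(N')$.

By Proposition 3.6(1), the sets $zU^a\sigma$, for $\sigma\in\prod\Sigma_v$, therefore have the same mass up to $O(\exp(-M^{45}))$. By Proposition 3.6(2), exactly $[U:U^a]$ of them partition $zU$. This gives (3.5).

The measure $\tilde\nu$ is exactly invariant under $a$, and $zU^aa=zaU^{a^{-1}}$. Also $[U:U^a]=[U:U^{a^{-1}}]\le q^{O(M^4)}$. Indeed, the ratio of the two indices is a value of the modular character $|\det\operatorname{Ad}|$ of $L(\mathbb A)$, which is trivial on the compact group $\mathcal C$. Apply (3.5) to $(z,a)$ and to $(za,a^{-1})$. This gives (3.6) for $g=a$, and right $U$-invariance gives the general case. ∎

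We next pass from right invariance to left invariance under other tori.

**Proposition 3.8.** *Let $(E'',\lambda',z)$ be a datum of height at most $M^{10}$, with homomorphism $\varphi'$. Suppose that $[E'':K]\le d^2$, that $z\in L(\mathbb A)y$, and that $\lambda'$ is $L(k^s)$-conjugate to $\lambda$. Let $\mathfrak m$ satisfy (3.1) for this datum at level $N$, with $\deg\mathfrak m\ll M^{10}$.*

*Suppose the ray class of $t\in(\mathbb A^1_{E''})^r$ modulo $\mathfrak m$ is a norm from $EE''$. Then*
$$\rho(\varphi'(t)z)=\rho(z)+O(\exp(-M^{30})).$$
*In particular, this holds when $t$ is an $e$-th power.*

*Proof.* The left side depends only on the ray class of $t$. The degree zero ray class group has order $q^{O(M^{10})}$. Apply Lemma 3.1 to $EE''$. By Fourier inversion, every element of the subgroup of norms is the norm of a product of $\lceil M^{11}\rceil$ steps of $EE''$. We may require these steps to avoid any given $O(h)$ places.

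The transporter from $\lambda$ to $\lambda'$ in $L$ is a torsor under the smooth connected group $Z_L(\lambda)$. It is defined over $EE''$ and has height $O(h)$. By Lang–Weil and Hensel's lemma, it has an integral point at all but $O(h)$ of the places of degree $\delta$. We avoid the exceptions, and also the places where $z$ is not integral.

For a step of $EE''$, let $b$ and $b'$ be its norms to $E$ and $E''$. These are steps, and the integral points of the transporter give
$$z^{-1}\varphi'(b')z\in Ua(b)U .$$
So we may replace $\varphi'(t)z$ by $zg_1\cdots g_s$, where $s=\lceil M^{11}\rceil$ and each $g_j$ lies in such a double coset. All the partial products have height $O(M^{12})$. Apply (3.6) $s$ times. ∎

### 3.6. Lowering the height

**Proposition 3.9.** *The measure $\nu$ is within $1/M$, in the norm $\|\cdot\|_N$, of an average of toral measures of $M^{10}$-admissible data $(E'',\lambda',y')$ with the following properties.*

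1. *$\lambda'$ is $L(k^s)$-conjugate to $\lambda$, and $y'\in L(\mathbb A)y$.*
2. *The $T_{\lambda'}$-invariant lines of height at most $M$ at $y'$ are exactly the $T_\lambda$-invariant lines of height at most $M$ at $y$, and the heights agree.*

*Proof.* Let $N'\ge N$ have degree a large multiple of $M$. By (2.1), $\nu$ meets only $q^{O(M)}$ points of $X/\mathcal K(N')$. Using Corollary 3.4 and Lemma 2.2, we can choose a representative with
$$|y|\le M,\qquad\rho(y)\ge q^{-M^2}.$$
It suffices to prove the statement for this representative and then conjugate back.

*The new field.* Take $\lambda'$ and $E'$ from Proposition 2.3. Let $\mathfrak m$, of degree $O(M^6)$, satisfy (3.1) for $(\lambda',y)$ at level $N$. Starting from $E'$, adjoin abelian extensions inside $EE'$ of conductor dividing $\mathfrak m$ for as long as possible. This stops after boundedly many stages, at a field $E''$.

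By the conductor-discriminant formula, $E''$ has height $O(M^6)$. By class field theory, every ray class of $E''$ modulo $\mathfrak m$ is a norm from $EE'=EE''$.

We check (A2). By linear disjointness, $E''=E'F$ for some field $F$ between $E_0$ and $E$. The height of $F$ is $O(M^6)\le h^{1/10}$. So $[F:K]\le d$ and $[E'':K]\le d^2$. If $F_1\subset E''$ has height at most $M$, linear disjointness gives
$$[FF_1:E_0]=[E'FF_1:E']=[E'F:E']=[F:E_0].$$
Hence $F_1\subset F$, and $[F_1:K]\le d$.

*The new base points.* We use the points $y'=y\,u\,a(b)$, where $u\in U$ and $b$ is a product of at most $\lceil M^3\rceil$ steps of the original datum. They satisfy $|y'|\ll M^3\delta=o(M^4)$, so (A1) holds. An $L$-invariant line has the same height at $y'$ as at $y$.

A $T_{\lambda'}$-invariant line of height at most $M$ at $y'$ has ordinary height at most $M^4$. It is therefore $L$-invariant, by Proposition 2.3(1). Together with (3.2), this proves (2). Applying (2) to Plücker lines proves (A3).

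*The approximation.* Let $\nu'$ be the toral measure of $(E'',\lambda',y)$. Call the points of $L(k)\backslash L(\mathbb A)y/U$ *cells*. Each cell met by $\nu'$ has a representative $z=\varphi'(t)y$ with $|z|\ll M^{10}$. By Proposition 3.8,
$$\rho(z)\ge\tfrac12q^{-M^2}.$$

The $\nu$-mass of this cell is $\rho(z)/\#(L(k)\cap zUz^{-1})$. If the cell has depth at most $M$, the denominator is $q^{O(M)}$, since it counts automorphisms of the vector bundle. By Corollary 3.4, applied to $\nu'$, the other cells have total $\nu'$-mass at most $M^{-10}$.

Define $f$ to be the ratio of $\nu'$-mass to $\nu$-mass on the cells of depth at most $M$ met by $\nu'$, and zero elsewhere. Then
$$0\le f\le q^{2M^2},\qquad 1-M^{-10}\le\int f\,d\nu\le1 .$$

Let $b$ be a product of $\lceil M^3\rceil$ independent random steps. Pull $f$ back to $\mathcal C$ and apply Lemma 3.1 and Parseval. This gives
$$\|\mathbb E\,(f\nu)a(b)-\nu\|_N\le M^{-10}+2^{-M^3}q^{2M^2}.$$

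With probability $1-O(1/h)$ the places of $b$ are distinct. Then (3.5) says that $\nu$ is almost uniformly distributed over $U/U^{a(b)}$ within each cell where $f\ne0$. So $f\nu$ and $\int_U\nu'u\,du$ agree modulo $U^{a(b)}$, up to $O(M^{-10})$ in total variation. Since $U^{a}a\subset aU$, their translates by $a(b)$ agree modulo $U$ with the same error. Therefore
$$\Big\|\nu-\mathbb E\int_U\nu'u\,a(b)\,du\Big\|_N\ll M^{-10}.$$
Finally, $\nu'u\,a(b)$ is the toral measure of $(E'',\lambda',y\,u\,a(b))$. ∎

## 4. Equidistribution

### 4.1. Descent to bounded scale

Let $h_0$ be large in terms of $N$ and $c$. Call an $h$-admissible datum *terminal* if $h\ge h_0$ and its scale satisfies $M\le h_0$. Then $M\geq(\log h_0)^4$. By Corollary 3.4, its measure gives mass at least $1-1/h_0$ to the compact set of points of depth at most $h_0$.

**Proposition 4.1.** *Let $\mathbf H$ be the Weil restriction of one of the groups $H=H_i$, generated by the class of $\lambda_H$. Suppose all $H$-invariant subspaces of $K^n$ have degree at most $c$ at $g$. Let $\mathcal S$ be the set of $\mathbf H$-invariant lines of height at most $h_0$ at $g$, and let $L_*$ be its connected stabilizer.*

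*Then $\mu_Hg$ is within $3/h_0$, in the norm $\|\cdot\|_N$, of an average of toral measures of terminal data $(E,\lambda,y)$ such that:*

1. *$\lambda$ is $L_*(k^s)$-conjugate to $\lambda_H$, and $y\in L_*(\mathbb A)g$;*
2. *the invariant lines of height at most $h_0$ at $y$ are those of $\mathcal S$, with the same heights.*

*In particular, for fixed $c$ the measures $\mu_Hg$ form a tight family.*

*Proof.* Start with any datum satisfying (A3) and $[E:K]\le d$. It is $h$-admissible for some $h\ge h_0$. If it is not terminal, apply Proposition 3.9, and do the same to each resulting datum.

A step at scale $M>h_0$ preserves the invariant lines of height at most $h_0$, and its group $L$ stabilizes them. The next scale is $(\log M)^{O(1)}\le M/2$. So the process ends, with total error at most $2/h_0$. In particular, the measures of all such starting data form a tight family.

It remains to approximate $\mu_Hg$ by an average of starting data satisfying (1) and (2). Since $\mathcal D_{\mathbf H}$ is rational, there is a sequence of maximal $k$-tori $D_j\subset\mathbf H$ which eventually leaves every proper subvariety. Let $\lambda_j$ be a conjugate of $\lambda_H$ lying in $D_j$, with field of definition $E_j$. As in Proposition 2.3, a line which is not $\mathbf H$-invariant is $T_{\lambda_j}$-invariant for only finitely many $j$.

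The data $(E_j,\lambda_j,1)$ satisfy (A3), because the trivial bundle is semistable. So along a subsequence their measures $\nu_j$ converge to a probability measure $\nu_\infty$ on $X_H$. Averaging $\nu_\infty$ over a compact open subgroup of $H(\mathbb A)$ gives a density in $L^1(\mu_H)$. By the mean ergodic theorem, convex combinations of its translates approximate the constant $1$.

There is therefore a compactly supported probability measure $\sigma$ on $H(\mathbb A)$ such that
$$\Big\|\mu_Hg-\int\nu_j\,xg\,d\sigma(x)\Big\|_N\le1/h_0$$
for large $j$. Only finitely many lines have height at most $h_0$ at some $xg$ with $x\in\operatorname{supp}\sigma$. For large $j$, the $T_{\lambda_j}$-invariant ones among them are $\mathbf H$-invariant. Their heights are the same at $xg$ as at $g$, since $\mathbf H$ has no characters. So the data $(E_j,\lambda_j,xg)$ satisfy (1), (2) and (A3). ∎

### 4.2. Invariance of the limit

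*Proof of Theorem 1.1.* Choose $\gamma_i$ and $x_i$ with $\gamma_ix_ig_i$ bounded, and pass to a subsequence on which it converges. Replacing $H_i$ by $\gamma_iH_i\gamma_i^{-1}$ reduces us to the case $g_i=1$. Proposition 4.1 applies with $c=0$ and gives tightness. So we may assume that $\mu_i$ converges to a probability measure $\mu$.

*The group $L$.* After a further extraction, each line is $\mathbf H_i$-invariant either for all large $i$ or for no large $i$. Let $L$ be the connected stabilizer of the lines of the first kind. Finitely many of them suffice to define it. Thus $\mathbf H_i\subset L\subset\mathbf G$ for large $i$.

Take $h_0$ large, and then $i$ large. In Proposition 4.1 we have $L_*=L$. By part (2) of that proposition, $L$ is also the intermediate group of each terminal datum. By Lemma 3.5, $L$ is generated by the class of $\lambda_{H_i}$. A $k$-character of $L$ is trivial on $\mathbf H_i$, and hence trivial. So $X_L$ is closed and supports $\mu$.

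Only finitely many parameters lie in a maximal torus of $L$. We may therefore assume that all the $\lambda_{H_i}$ belong to one $L(k^s)$-conjugacy class $\mathcal Z$.

*Invariance under tori.* Let $\tilde\mu$ be the lift of $\mu$ to $L(\mathbb A)$, and let $B$ be its left stabilizer. This is a closed subgroup containing $L(k)$. Let $\lambda'\in\mathcal Z$ lie in a maximal $k$-torus of $L$, with field of definition $E'$ and homomorphism $\varphi'$. We claim that
$$\varphi'(t)^e\in B\qquad\text{for all }t\in(\mathbb A_{E'}^1)^r.\tag{4.1}$$

Fix $t$, a point $z\in L(\mathbb A)$ and a group $U=L(\mathbb A)\cap\mathcal K(N)$. For a measure $\nu$ on $X_L$, put
$$\Delta(\nu)=\tilde\nu(\varphi'(t)^ezU)-\tilde\nu(zU).$$
This is the integral of a fixed locally constant function of compact support. That function extends to a bounded function on $X/\mathcal K(N_1)$, for some $N_1$.

Apply Proposition 4.1 at level $N_1$, and let $\nu$ be one of the terminal measures. If $\Delta(\nu)\ne0$, the support of $\tilde\nu$ meets one of the two fixed compact sets above. Conjugating by $L(k)$, we can choose a representative with $y$ in that set. For large $h_0$, the heights of $y$, $z$, $E'$ and $\lambda'$ are then below the scale $M$. Proposition 3.8 gives $\Delta(\nu)=O(\exp(-M^{30}))$.

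This bound tends to zero uniformly as $h_0\to\infty$. Letting $i\to\infty$ and then $h_0\to\infty$ gives $\Delta(\mu)=0$, which proves (4.1).

*Invariance under unipotent groups.* Fix a place $v$. Consider a maximal $k_v$-torus $D$ of $L$, and a parameter $\lambda'$ which lies in $D$ and belongs to a Galois conjugate of $\mathcal Z$. Let $F/K_v$ be its field of definition. Form the elements
$$\mathrm N_{F/K_v}(\lambda'(x))^e,\qquad x\in(\mathcal O_F^\times)^r.\tag{4.2}$$

If $D$ is defined over $k$, these lie in $B$ by (4.1). The smooth rational variety $\mathcal D_L$ satisfies weak approximation, and the orbit maps $L(k_v)\to\mathcal D_L(k_v)$ are open. So any $D$ is conjugate to a $k$-torus by elements arbitrarily close to $1$. As $B$ is closed, it contains all the elements (4.2). They generate a normal subgroup $B_v$ of $L(k_v)$.

The parameters lying in $D$ that we have used span $X_*(D)\otimes\mathbb Q$. Indeed, their span is stable under the Weyl group, and their conjugates generate the maximal reductive quotient of $L_{\bar k}$. Taking $x$ to be a $J$-th power in (4.2) now shows that $B_v\cap D(k_v)$ is Zariski dense in $D$.

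Choose $\zeta$ in this intersection on which no nonzero weight of $\operatorname{Lie}L$ takes the value $1$. For each $k_v$-cocharacter $\eta$ of $D$, the map $w\mapsto w\zeta w^{-1}\zeta^{-1}$ is an automorphism of the variety $V_L(\eta)$ [Bo, 9.3]. Thus $V_L(\eta)(k_v)\subset B_v$.

We have shown that $L(\mathbb A)^+\subset B$. The group $L(\mathbb A)^+$ is normal. It is also unimodular, being topologically generated by elements of finite order. So left invariance under it implies right invariance. ∎

*Proof of Corollary 1.2.* Outside the stated exceptions, every subsequence has a further subsequence with $L=\mathbf G$. At a place where $G$ splits, $B$ contains $G(K_v)$. Strong approximation [Pr] says that $G(K)G(K_v)$ is dense in $G(\mathbb A)$. So $B=G(\mathbb A)$. ∎

### 4.3. Homogeneity

*Proof of Theorem 1.3.* Keep the normalization $g_i=1$.

(1) Let $L_1\subset G$ be the Zariski closure of $L(k^s)\subset G(K^s)$. It is a smooth connected $K$-group without characters, and $L\subset\operatorname{Res}L_1$. It suffices to prove $L(\mathbb A)^+=L_1(\mathbb A)^+$.

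Work over $K^s$. Let $S$ be the image of one of the parameters generating $L$, and let $\eta$ be a generic cocharacter of $S$. Put $V=V_{L_1}(\eta)$. The group $\Gamma=V_L(\eta)(k^s)$ is Zariski dense in $V$ [CGP, 2.1.9] and is normalized by $S(K^s)$. We show that these two properties force $\Gamma=V(K^s)$, by induction on $\dim V$.

Take the last nontrivial term of the lower central series of $V$, and then its last nontrivial image under a power of $p$. This gives a smooth connected central subgroup $V'$, killed by $p$, in which $\Gamma\cap V'$ is dense. Since $S$ has no zero weight on $\operatorname{Lie}V'$, the group $V'$ is a vector group with linear $S$-action [CGP, B.4.3].

Consider the subring of $\prod_\chi K^s$ generated by $S(K^s)$, where $\chi$ runs over the distinct weights of $V'$. It surjects onto each factor, since no $\chi$ is divisible by $p$. If two projections had the same kernel, the two weights would differ by a field automorphism. They would then have the same kernel in $S(K^s)$, and so be mutually inverse. This is impossible, as inversion is not additive.

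By the Chinese remainder theorem, the subring is the whole product. So $\Gamma\cap V'$ is a dense linear subspace and equals $V'(K^s)$. Passing to $V/V'$ completes the induction.

The same holds for $-\eta$. The open cell now gives $L_1(K^s)=L(k^s)\,Z_{L_1}(S)(K^s)$. Hence $L$ is normal in $\operatorname{Res}L_1$. The two groups have the same rank, so the quotient is unipotent. Every cocharacter of $\operatorname{Res}L_1$, and the subgroup it contracts, therefore lies in $L$. This proves (1).

(2) Let $B_0$ be the closure of $L(K)L(\mathbb A)^+$. By strong approximation, it contains the image of the adelic points of the simply connected cover of $[L,L]$. So it contains all commutators, and $L(\mathbb A)/B_0$ is a locally compact abelian group.

The image of $\mu_{H_i}$ in this group is the Haar measure of a compact subgroup. Its Fourier transform takes only the values $0$ and $1$. By tightness the same is true for the image of $\mu$, which is therefore the Haar measure of a compact subgroup. As $\tilde\mu$ is left $B_0$-invariant, it is a Haar measure on the preimage of that subgroup.

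(3) For large $p$, part (1) applies, and $L$ is a $K$-group generated by conjugates of the image of $\lambda_0$. Its degree is bounded independently of $p$.

In characteristic zero, such a group has a Levi decomposition $L^{\rm red}\ltimes R$, where $R=\exp\mathfrak r$ has the Campbell–Hausdorff group law. Since the group is generated by tori, it has no additive quotient. So $\mathfrak r/[\mathfrak r,\mathfrak r]$ is spanned by the $L^{\rm red}$-translates of its vectors of nonzero weight. These statements hold for large $p$ as well, because an ultraproduct of counterexamples would be a counterexample in characteristic zero.

At a place where $L^{\rm red}$ splits, $L(\mathbb A)^+\cap R(K_v)$ therefore surjects onto the abelianization of the nilpotent group $R(K_v)$. So it equals $R(K_v)$. Strong approximation gives $R(\mathbb A)\subset B_0$, and the proof of (2) applies. ∎

*Proof of Corollary 1.4.* The Plücker vector $w$ of an $H_i$-invariant subspace is fixed by a maximal torus of $G$, so its $G$-orbit is closed. One of a fixed finite set of homogeneous $G$-invariants of positive degree is therefore nonzero at $w$. The product formula bounds the degree of the subspace at $g_i$ from above, and Proposition 4.1 gives tightness.

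No root is divisible by $p$, so we may take $k=K$. The group $L$ contains a maximal torus of $G$. Its geometric unipotent radical is thus generated by root groups, and is defined over $K$. If it were nontrivial, the determinant of the action on its Lie algebra would be a nontrivial $K$-character of $L$. So $L$ is reductive, and Theorem 1.3(2) applies. Under the last hypothesis, $L=G$. ∎

### 4.4. Examples

**Unbounded weights.** Let $K=\mathbb F_q(t)$ and $G=\mathrm{SL}_2\times\mathrm{SL}_2$. Let $H_i$ be the graph of the $i$-th power of Frobenius. The measure $\mu_{H_i}$ pairs the bundle $\mathcal O(a)\oplus\mathcal O(-a)$ with $\mathcal O(p^ia)\oplus\mathcal O(-p^ia)$. The mass at $a=0$ stays in a compact set, and the rest escapes. Every limit therefore has mass strictly between $0$ and $1$. So the conjecture, read literally as in [ST], is false over function fields.

**The subfield.** Let $p=2$, $k=K^2$ and $G=\mathrm{SL}_2$. Let the $H_i$ be the norm one tori of distinct separable quadratic extensions of $k$, embedded over $k$ and viewed over $K$. By Hilbert's Theorem 90, a point of $H_i(\mathbb A)$ has the form $z/\bar z$. Its image in $\mathrm{PGL}_2$ is that of $z^2$, which lies in $\mathrm{PGL}_2(\mathbb A_k)$. So all the $\mu_{H_i}$ are supported on one closed null subset of $X_G$.

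However, $G$ is the only smooth connected $K$-subgroup containing two nonisomorphic anisotropic tori. If Theorem 1.1 held with $k=K$, the limit would be $\mu_G$.

**Pairs of rank two bundles.** Finally, consider the case studied in [ST]. Here $G=\mathrm{PGL}_2\times\mathrm{PGL}_2$, and $H_i$ is the diagonal copy of the torus $S_i$ of a hyperelliptic curve $C_i$, with genus tending to infinity. We have $g_i=(y_i,s_iy_i)$, where $y_i$ represents the pushforward of $\mathcal O_{C_i}$ and $s_i\in S_i(\mathbb A)$ represents a line bundle.

Both marginals are tight by Corollary 1.4, and Theorem 1.3(1) applies. The group $L$ surjects onto both factors. If $L\ne G$, both projections are isogenies which are isomorphisms on a maximal torus. So $L$ is the graph of conjugation by some $\theta\in\mathrm{PGL}_2(K)$.

In that case the two components of $\gamma_i$ satisfy $\gamma_i''=\theta\gamma_i'\beta_i$ with $\beta_i\in S_i(K)$. Theorem 1.1(1) then shows that $y_i^{-1}\beta_is_iy_i$ is bounded. This means that the line bundles are represented, modulo pullbacks from $\mathbb P^1$, by effective divisors of bounded degree. If no subsequence has this property, then $L=G$. Every limit is then a multiple of the natural measure on each component of $\mathrm{Bun}_2(\mathbb P^1)\times\mathrm{Bun}_2(\mathbb P^1)$.

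## Appendix A. Generalities on heights

A finite collection of varieties, groups and morphisms over $k$ has *height $O(R)$* if it is given by boundedly many polynomials of bounded degree, with coefficients of logarithmic height $O(R)$. Here $R\ge1$.

The height of a separable extension of bounded degree is the least height of a polynomial defining it. Up to bounded factors and an additive constant, this is its genus. One inequality follows from the Hurwitz formula, and the other from choosing a primitive element by Riemann–Roch. So subfields, composita and Galois closures of fields of height $O(R)$ have height $O(R)$. There are $q^{O(R)}$ such fields. An object over an extension is measured together with that extension. A parameter is measured by the projectors onto its weight spaces.

**Lemma A.1.** *Given data of height $O(R)$, the following can be found with height $O(R)$:*

- *connected stabilizers, normal closures of smooth connected subgroups, and the lines of Lemma 2.1;*
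- *a maximal torus of a smooth connected group, and the parameters lying in it;*
- *centralizers and transporters of parameters;*
- *the variety of maximal tori, its Weyl cover, and a birational map to it from affine space.*

*Moreover, data of height $O(R)$ have good reduction outside $O(R)$ places. Reduction there preserves group laws, smoothness, dimension, geometric irreducibility, dominance, open immersions and finite étale covers.*

*Proof.* Suppose there is a sequence of counterexamples, with bounds $R_i$, for which the required constants tend to infinity. Let $k^*$ be a nonprincipal ultrapower of $k$. Let $k_0\subset k^*$ be the subfield represented by sequences of height $O(R_i)$. The given data are defined over $k_0$.

Fix a separating element $\xi$ of $k$. Each $x\in k$ has the form $\sum_{j<p}\xi^jx_j^p$, where the height of $x_j$ is at most a constant times one plus the height of $x$. So $\xi$ is a $p$-basis of both $k_0$ and $k^*$. The extension $k^*/k_0$ is therefore separable.

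Each listed object exists over an arbitrary field, and its defining property is preserved by separable extension. Construct it over $k_0$. Its finitely many coefficients are represented by sequences of height $O(R_i)$. The defining properties are first order in these coefficients, in the field $k$ together with its separable and algebraic closures. By Łoś's theorem we obtain the required objects for almost all $i$, a contradiction.

For good reduction, spread out the data and the stated properties over a finitely generated subring of $k_0$. Its inclusion in $k^*$ is represented by homomorphisms to $k$, for almost all $i$. These send the generators to elements of height $O(R_i)$, which are integral outside $O(R_i)$ places. The data have good reduction at all the remaining places, again a contradiction. ∎
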